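\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\lam}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\Om}{\Omega}
\newcommand{\ap}{\aleph}
\newcommand{\elinf}{\ell^\infty}
\newcommand{\embeds}{\hookrightarrow}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Isomorphic types of injective dual Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Banach space is \emph{injective} if it is complemented in every Banach space which contains it. We prove that an injective space which is isomorphic to a dual space is isomorphic to $L^\infty(\mu)$, where $\mu$ is a direct sum of probability measures. Hence the classical question whether an injective space is isomorphic to a $1$-injective one has a positive answer for all dual spaces. For second duals, this is a theorem of Haydon from 1978. We also list the spaces which occur. Each is described by finitely many cardinals.
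\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Goodner, Nachbin, Kelley and Hasumi, the $1$-injective Banach spaces are the spaces $C(K)$ with $K$ extremally disconnected (see \cite{La}). It has long been asked whether every injective space is isomorphic to one of these; for recent statements of the question, see \cite{A,KR}. For dual spaces, there are several partial answers. Grothendieck \cite{G} showed that a $1$-injective dual space is the dual of an $L^1$ space. An infinite dimensional injective space with a separable predual is isomorphic to $\elinf$, by a theorem of Lindenstrauss \cite{Li}. Rosenthal \cite{R1} classified the spaces $L^\infty(\mu)$ for finite $\mu$, and proved that an infinite dimensional injective second dual either is isomorphic to $\elinf$ or contains $\elinf(\ap_1)$. Haydon \cite{H} then proved that every injective second dual is isomorphic to some $\elinf(\G)$. His theorem is the closest earlier result known to us. Here we settle the question for arbitrary dual spaces, by proving the following.
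\begin{enumerate}
\item Every injective dual space is isomorphic to a $1$-injective space $L^\infty(\mu)$, taken from an explicit list (Theorem~\ref{class}).
\item If $Y^*$ is infinite dimensional, injective, and contains no copy of $\elinf(\ap_1)$, then it is isomorphic to $L^\infty(\{-1,1\}^\ka)$, where $\ka$ is the density character of $Y$ (Theorem~\ref{ccc}).
\end{enumerate}
Since $Y^*$ is injective exactly when $Y$ is an $\mathcal{L}_1$ space \cite{LR}, the first result identifies the duals of all $\mathcal{L}_1$ spaces. No axioms beyond ZFC are used.

The method grows out of Leung's classification of atomic weak $L^p$ spaces \cite{Le}. Its central step \cite[Propositions 9 and 10]{Le} is a count. Each vector has countable support, so fewer than $\ka$ vectors occupy fewer than $\ka$ coordinates when $\ka$ is uncountable. A transfinite induction can therefore produce $\ka$ vectors which are exactly disjoint. We apply this count to Walsh spectra, and obtain long sequences of signs whose mixed moments vanish exactly. The main new step is to combine these signs in blocks, so that an arbitrarily weak correlation becomes an almost perfect one. As in \cite{Le}, the isomorphisms then come from the decomposition method. A related transfinite selection of martingale differences is made in \cite{JS}.

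We now fix the notation. Scalars may be real or complex. We write $X\sim Z$ if $X$ and $Z$ are isomorphic, and $X\embeds Z$ if $Z$ has a subspace isomorphic to $X$. The density character of $X$ is $\dens X$, and $\elinf(\lam,X)$ is the $\elinf$-sum of $\lam$ copies of $X$. Products of copies of $\{-1,1\}$ carry the product $\sigma$-algebra and the Haar probability $\PP$. For an infinite cardinal $\ka$, put
\[ M_\ka=L^\infty(\{-1,1\}^\ka), \]
and let $M^0_\ka$ be the subspace of functions of mean zero. The spaces $M_\ka$ and their $\elinf$-sums are $1$-injective. A \emph{cylinder of rank $N$} is a subset of $\{-1,1\}^\ka$ obtained by prescribing $N$ coordinates. If $g_C$ denotes the average of $g\in M_\ka$ over the cylinder $C$, then martingale convergence gives
\begin{equation}\label{norm}
 \|g\|=\sup_C|g_C| .
\end{equation}

\begin{pr}\label{easy}
Let $\ka\le\ka'$ be infinite cardinals. Then $M_\ka$ embeds isometrically into each of $M_{\ka'}$, $M^0_\ka$ and $\elinf(\ka)$. It is isometric to $\elinf(\ap_0,M_\ka)$.
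\end{pr}

\begin{proof}
The first embedding is clear. For the second, multiply by an additional coordinate function. For the third, use (\ref{norm}). Finally, $\{-1,1\}^\ka$ is, up to a null set, the union of an infinite sequence of disjoint cylinders.
\end{proof}

We use Pe\l czy\'nski's decomposition method in the following form.

\begin{thm}\label{pdm}
Let $Z$ be injective, with $Z\sim\elinf(\ap_0,Z)$. If $Z\embeds X$, then $X\sim X\oplus Z$. If, in addition, $X$ is injective and $X\embeds Z$, then $X\sim Z$.
\end{thm}

\begin{proof}
Write $X\sim X_1\oplus Z$. Since $Z\sim Z\oplus Z$, we get $X\sim X\oplus Z$. Under the additional hypothesis, $Z\sim X\oplus X_2$, and so $Z\sim\elinf(\ap_0,X\oplus X_2)\sim X\oplus Z$.
\end{proof}

\section{The predual. Preliminaries}

From now on, $X=Y^*$ is an infinite dimensional injective space. The purpose of this section is to place $Y$ inside an $L^1$ space, and to find an operator on that space which fixes $Y$.

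Given sets $\G$ and $I$, put $G=\{-1,1\}^I$ and $\Om=\G\times G$. The sets $G_\g=\{\g\}\times G$ are the \emph{summands} of $\Om$. A subset of $\Om$ is measurable if its trace on each summand is measurable, and $\mu$ is the sum of the Haar probabilities of the summands. We write $L=L^1(\Om,\mu)$, so that $L^*$ is the $\elinf$-sum of the spaces $L^\infty(G_\g)$.

\begin{pr}\label{setup}
There are a set $\G$ and an infinite set $I$ such that, after an equivalent renorming of $Y$,
\begin{enumerate}
\item $Y\subseteq L$, and $\chi_{G_\g}Y\ne\{0\}$ for every $\g\in\G$,
\item the restriction map $Q:L^*\to X$ has a bounded linear right inverse $E$.
\end{enumerate}
If $d_\g=\max\{\ap_0,\dens(\chi_{G_\g}Y)\}$, then
\begin{equation}\label{upper}
 X\embeds\Big(\sum_{\g\in\G}\oplus M_{d_\g}\Big)_{\elinf} .
\end{equation}
\end{pr}

\begin{proof}
Embed $X$ in a space $C(K)$, and let $p:C(K)\to X$ be a projection. Then $p^*$ embeds $Y\subseteq X^*$ isomorphically into $C(K)^*$, and $\la p^*y,x\ra=\la y,x\ra$ for $x\in X$, $y\in Y$. Thus the functionals on this copy of $Y$ extend to $C(K)^*$ in a bounded linear way.

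By the theorems of Kakutani and Maharam \cite{La}, $C(K)^*$ is an $\ell^1$-sum of spaces $L^1(\{-1,1\}^{I_\g})$, where $I_\g$ may be empty. Enlarge all the $I_\g$ to one infinite set $I$. The old space is complemented in the new one by conditional expectations, so functionals still extend linearly. Discarding the summands on which $Y$ vanishes, we obtain (1) and (2).

An integrable function on $G$ depends on countably many coordinates. Hence all members of $\chi_{G_\g}Y$ depend on a single set $I'_\g$ of at most $d_\g$ coordinates. The $\ell^1$-sum $L'$ of the spaces $L^1(\{-1,1\}^{I'_\g})$ lies between $Y$ and $L$. Therefore $x\mapsto (Ex)|_{L'}$ is an isomorphic embedding, which proves (\ref{upper}).
\end{proof}

Let $R=EQ:L^*\to L^*$. Since $R$ factors through $X$, a space $Z$ embeds into $X$ as soon as there is an operator $U:Z\to L^*$ for which $RU$ is bounded below. For a measurable $B\subseteq\Om$, put
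\[ \Phi(B)=\bigvee\{|Rf| : f\in L^*,\ |f|\le\chi_B\}, \]
the supremum being taken in the lattice $L^*$. Then $0\le\Phi(B)\le\|R\|$. The set function $\Phi$ is finitely additive, because $|Rf_1|+|Rf_2|=\bigvee_{|z|=1}|R(f_1+zf_2)|$.

Recall that $L$ is a band in the AL-space $L^{**}$. Let $L_s$ be the complementary band. Splitting $R^*|_L$ accordingly, we get operators $T:L\to L$ and $S:L\to L_s$ with
\[ \la u,Rf\ra=\la Tu,f\ra+(Su)(f),\qquad u\in L,\ f\in L^*. \]
For $y\in Y$ the left side equals $\la y,f\ra$. Hence
\begin{equation}\label{fix}
 Ty=y\qquad\text{for all } y\in Y.
\end{equation}
Every bounded operator between AL-spaces is dominated by a positive one \cite[Theorem IV.1.5]{S}; in the complex case, apply this to the real and imaginary parts. Fix positive operators $\hat T:L\to L$ and $\hat S:L\to L_s$ with $|Tu|\le\hat T|u|$ and $|Su|\le\hat S|u|$. Put $K=\|\hat T\|$ and $\sigma_\g=\hat S\chi_{G_\g}$. We regard $\sigma_\g$ as a finitely additive measure on $\Om$. The next lemma, whose first part goes back to Yosida and Hewitt \cite{YH}, allows us to disregard $S$ locally.

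\begin{lem}\label{sing}
Let $\g\in\G$, and let $B\subseteq\Om$ have finite measure.
\begin{enumerate}
\item For each $\ep>0$, there is a set $B'\subseteq B$ with $\mu(B\setminus B')<\ep$ and $\sigma_\g(B')=0$.
\item If $\sigma_\g(B)=0$, then $\la v,Rf\ra=\la Tv,f\ra$ whenever $v$ is bounded and supported on $G_\g$, and $f\in L^*$ is supported on $B$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\sigma_\g\wedge\chi_B=0$ in $L^{**}$, there are sets $B_k\subseteq B$, $k\ge1$, with $\sigma_\g(B_k)+\mu(B\setminus B_k)<2^{-k}\ep$. Their intersection serves as $B'$. For (2), note that $|(Sv)(f)|\le\|v\|_\infty\|f\|_\infty\sigma_\g(B)$.
\end{proof}

Lastly, we represent $T$ by measures. Write $(u\otimes f)(s,t)=u(s)f(t)$ for $s\in G$, $t\in\Om$. Call a finite scalar measure $\xi$ on $G\times\Om$ \emph{tame} if the marginals of $|\xi|$ have integrable densities with respect to $\PP$ and $\mu$. Identifying $G_\g$ with $G$, we claim that there is a tame measure $m_\g$ such that
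\begin{equation}\label{rep}
 \la Tu,f\ra=\int u\otimes f\,dm_\g,\qquad u\in L^1(G_\g),\ f\in L^*,
\end{equation}
and the first marginal of $|m_\g|$ is at most $K\PP$.

Indeed, on each $G\times G_{\g'}$, the formula $A\times B\mapsto\la T\chi_A,\chi_B\ra$ defines an additive function on the clopen sets. It is dominated by the function defined in the same way from $\hat T$. By compactness, both extend to measures. The sum over $\g'$ of the dominating measures has first marginal at most $K\PP$, and its second marginal has density $\hat T\chi_{G_\g}$. Formula (\ref{rep}) follows by approximation. In particular, $T(L^1(G_\g))$ is supported on countably many summands.

\section{The large part of an operator}

In this section, we use counting to split $T$ into a part whose range is small and a part which correlates many pairs of Walsh functions. We then deduce from (\ref{fix}) that the second part cannot have small norm.

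Let $W$ be the group of signed Walsh functions $s\mapsto\pm\prod_{i\in F}s_i$ on $G$, where $F\subseteq I$ is finite. A function on $G$ which occurs in the second variable of $G\times\Om$ is understood to be composed with the projection $\Om\to G$. The following lemma is our form of the count in \cite{Le}.

\begin{lem}\label{count}
If $\xi$ is tame, then the functions
\[ a\mapsto\int a\otimes1\,d\xi,\qquad b\mapsto\int1\otimes b\,d\xi \]
on $W$ have countable supports. Consequently, if $\ka>\ap_0$, then for any family of fewer than $\ka$ tame measures, all these functions vanish outside a single subset of $W$ of cardinality less than $\ka$.
\end{lem}

\begin{proof}
They are the Walsh coefficients of integrable functions on $G$, each of which depends on countably many coordinates.
\end{proof}

Note that a tame measure remains tame when it is multiplied by a function integrable with respect to it.

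Let $\ka\le|I|$ be a cardinal of uncountable cofinality, and let $\g\in\G$. For $Z\subseteq W$ with $|Z|<\ka$, let $\cC(Z)$ be the closed convex hull of
\[ \{a\otimes b: a,b\in W\setminus Z\} \]
in the real space $L^2(|m_\g|)$. Let $\cC$ be the intersection of all these sets. It is closed and convex, it contains $0$, and its members have modulus at most $1$.

There is a member $c_{\g,\ka}$ of $\cC$ such that every member of $\cC$ vanishes almost everywhere outside
\[ D_{\g,\ka}=\{c_{\g,\ka}\ne0\}. \]
To see this, choose $(c_k)_{k\ge1}$ in $\cC$ so that $\bigcup_k\{c_k\ne0\}$ has the largest possible measure. Let $t_k$ be independent and uniformly distributed on $[0,2^{-k}]$. Then $\sum t_kc_k\in\cC$. By Fubini's theorem, this sum is almost surely non-zero almost everywhere on the union.

\begin{lem}\label{small}
Let $f\in L^1(|m_\g|)$ vanish on $D_{\g,\ka}$. Then $\int(a\otimes b)f\,d|m_\g|\ne0$ for fewer than $\ka$ pairs $(a,b)\in W\times W$.
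\end{lem}

\begin{proof}
We may take $f$ to be real. Suppose that the conclusion fails. As $\cf\ka>\ap_0$ and $W=-W$, there is a $\delta>0$ such that the integral is at least $\delta$ for $\ka$ pairs. By Lemma~\ref{count}, each element of $W$ occurs in only countably many of these pairs. So if $|Z|<\ka$, one of the pairs has both entries outside $Z$. The weakly compact sets
\[ \Big\{c\in\cC(Z):\int cf\,d|m_\g|\ge\delta\Big\} \]
are therefore non-empty and directed downwards. A common point belongs to $\cC$, and so vanishes outside $D_{\g,\ka}$. Its product with $f$ is then zero, a contradiction.
\end{proof}

Define $T_\ka:L\to L$ by
\[ \la T_\ka u,f\ra=\int_{D_{\g,\ka}}u\otimes f\,dm_\g,\qquad u\in L^1(G_\g),\ f\in L^*. \]
The properties of the marginals show that $T_\ka$ is well defined and $\|T_\ka\|\le K$. Apply Lemma~\ref{small} to the restrictions of $m_\g$ to the sets $(G\times G_{\g'})\setminus D_{\g,\ka}$. Only countably many of these restrictions are non-zero. It follows that $T-T_\ka$ annihilates all but fewer than $\ka$ of the Walsh functions on $G_\g$. Thus
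\begin{equation}\label{range}
 \dens\big((T-T_\ka)L^1(G_\g)\big)<\ka\qquad\text{for all }\g\in\G.
\end{equation}
We also set $T_0=T$.

For any cardinal $\ka$, let
\[ \G_\ka=\{\g\in\G:d_\g\ge\ka\},\qquad\nu(\ka)=\max\{|\G_\ka|,\ap_0\}, \]
and put $\lam_0=\nu(0)=\max\{|\G|,\ap_0\}$. Call $\ka$ \emph{admissible} if $\ka>\lam_0$, $\G_\ka\ne\emptyset$, and $\nu(\ka')<\cf\ka$ for some cardinal $\ka'<\ka$. In this case $\ka\le|I|$ and $\cf\ka>\ap_0$, so $T_\ka$ is defined. Every successor cardinal $\ka>\lam_0$ with $\G_\ka\ne\emptyset$ is admissible.

Let $\ka$ be admissible or $0$. A \emph{$\ka$-site} is a pair $(u,B)$, where $u$ is a bounded probability density supported on a single summand $G_\g$, $B$ is a measurable set meeting finitely many summands, and
\[ \|\chi_BT_\ka u\|>\tfrac12,\qquad\sigma_\g(B)=0. \]
Sites are \emph{disjoint} if their sets $B$ are disjoint. A set $\G'\subseteq\G$ is \emph{invariant} if $T$ maps $L^1(\G'\times G)$ into itself. By the last sentence of \S2, every $\G'\subseteq\G$ is contained in an invariant set of cardinality at most $\max\{|\G'|,\ap_0\}$.

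\begin{pr}\label{exist}
Let $\ka$ be admissible or $0$, and let $\G'$ be an invariant set which does not contain $\G_\ka$. Then there is a $\ka$-site $(u,B)$ with $B\cap(\G'\times G)=\emptyset$.
\end{pr}

\begin{proof}
Let $\Pi$ be multiplication by the characteristic function of $(\G\setminus\G')\times G$. We first show that $\|\Pi T_\ka\|>\frac12$. Otherwise, $\mathrm{Id}-\Pi T_\ka$ is invertible on $L$. By invariance, $\Pi T=\Pi T\Pi$. Hence (\ref{fix}) gives $z=\Pi Tz$ for $z\in\Pi Y$, or
\begin{equation}\label{inv}
 z=(\mathrm{Id}-\Pi T_\ka)^{-1}\Pi(T-T_\ka)z,\qquad z\in\Pi Y.
\end{equation}
If $\ka=0$, this says that $\Pi Y=\{0\}$, contrary to Proposition~\ref{setup}(1).

If $\ka$ is admissible, choose $\ka'<\ka$ with $\nu(\ka')<\cf\ka$. The space $(T-T_\ka)\Pi Y$ lies in the closed span of the spaces $(T-T_\ka)(\chi_{G_\g}Y)$, $\g\in\G$. Those with $\g\notin\G_{\ka'}$ span a space of density at most $\lam_0\cdot\ka'<\ka$. There are fewer than $\cf\ka$ others, and each has density less than $\ka$ by (\ref{range}). So (\ref{inv}) gives $\dens\Pi Y<\ka$. This is impossible, since $d_\g\ge\ka$ for some $\g\notin\G'$.

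The unit ball of $L$ is the closed absolutely convex hull of the bounded probability densities supported on single summands. Hence $\|\Pi T_\ka u\|>\frac12$ for one such density $u$. Take for $B$ a large finite union of summands outside $\G'\times G$, and shrink it by Lemma~\ref{sing}(1).
\end{proof}

\section{A single site}

This section contains the main construction. It shows that one $\ka$-site suffices to recover, through $T$, the averages of a function in $M^0_\ka$ over all cylinders of a given rank.

The idea is as follows. We select $\ka$ pairs $(a_\al,b_\al)$ of Walsh functions and arrange them in long finite blocks, so that the average of $a_\al\otimes b_\al$ over each block is close to $c_{\g,\ka}$. If a Riesz product gives the $a_\al$ in a block a small bias, then the majority of the corresponding $b_\al$ follows the bias, up to the sign of $c_{\g,\ka}$. Multiplying the majorities of two blocks removes this sign.

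\begin{pr}\label{block}
Let $\ka$ be admissible, and let $(u,B)$ be a $\ka$-site with $u$ supported on $G_\g$. Put $\beta=\|\chi_BT_\ka u\|$, and choose $\psi$ with $|\psi|\le\chi_B$ and $\la T_\ka u,\psi\ra=\beta$. Let $\varphi\in L^\infty(G_\g)$, $N\in\N$ and $\eta>0$. Then there is a measure preserving map $\pi:G\to\{-1,1\}^\ka$, also regarded as a map on $\Om$, with the following property. For each cylinder $C$ of rank at most $N$, there is a bounded probability density $v$ on $G_\g$ such that
\begin{enumerate}
\item $\int v\varphi=\int u\varphi$,
\item $\|\chi_{B\cap\{\pi\in C\}}T_\ka v\|\ge\beta-\eta$,
\item $|\la Tv,\psi\cdot(g\circ\pi)\ra-\beta g_C|\le2\eta\|g\|$ for all $g\in M^0_\ka$.
\end{enumerate}
\end{pr}

\begin{proof}
Write $m=m_\g$, $c=c_{\g,\ka}$ and $D=D_{\g,\ka}$. Define
\[ \rho=(u\otimes1)|m|,\qquad\tau=\chi_D(u\otimes\psi)m,\qquad\tau'=(1-\chi_D)(u\otimes\psi)m. \]
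Then $\|\rho\|\le K$, $|\tau|\le\chi_D\rho$, and $\int d\tau=\beta$. Choose $\delta>0$ so that the set $H=\{0<|c|<\delta\}$ satisfies $\rho(H)<\eta/3$. Next choose $t>0$, and then an odd integer $n>t^2$, so that
\begin{equation}\label{const}
 \frac{16K}{t^2\delta^2}<\frac{\eta}{6N},\qquad
 \frac{2}{\delta}\Big(\frac{Ke^{2Nt^2}(2+4K)}{n}\Big)^{1/2}<\frac{\eta}{6N}.
\end{equation}
Put $\theta=t/\sqrt n<1$. The lexicographic order on $\ka\times\{0,1\}\times\{1,\dots,n\}$ has type $\ka$. This divides $\ka$ into intervals $J(j,k)$ of length $n$, where $j<\ka$ and $k\in\{0,1\}$. We call them \emph{blocks}.

\medskip
\noindent\underline{Step 1}. Selection of the signs.

We choose $a_\al,b_\al\in W$ by induction on $\al<\ka$. The same letters will denote the functions $a_\al\otimes1$ and $1\otimes b_\al$ on $G\times\Om$. A \emph{monomial} is a finite product of factors with distinct indices, the factor with index $\al$ being one of $a_\al$, $b_\al$, $a_\al b_\al$. Its \emph{last} factor is the one with the largest index. Let $\Xi$ consist of the six tame measures
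\[ \rho,\quad\chi_H\rho,\quad\tau,\quad\tau',\quad(u\PP)\times\PP,\quad(u\varphi\PP)\times\PP, \]
the last two being placed on $G\times G_\g$. We require the following.
\begin{enumerate}
\item[(A)] A monomial whose last factor is $a_\al$ or $b_\al$ has integral zero with respect to every member of $\Xi$.
\item[(B)] A monomial whose last factor is $a_\al b_\al$ has integral zero with respect to $\tau'$.
\item[(C)] $\int e_\al(a_\al b_\al-c)\,d\rho\le1$, where $e_\al$ is the sum of $a_{\al'}b_{\al'}-c$ over the indices $\al'<\al$ in the block of $\al$.
\end{enumerate}

Suppose that the choice has been made below $\al$. There are fewer than $\ka$ monomials $w$ in the earlier indices, the empty product included. Apply Lemma~\ref{count} to the measures $w\xi$, $\xi\in\Xi$, and Lemma~\ref{small} to the measures $w\tau'$. We obtain a set $Z\subseteq W$, $|Z|<\ka$, such that (A) and (B) hold for any choice of $a_\al,b_\al$ outside $Z$. The continuous affine function $f\mapsto\int e_\al(f-c)\,d\rho$ vanishes at the point $c$ of $\cC(Z)$. Hence some choice outside $Z$ satisfies (C) as well, and the induction continues.

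Condition (C) is the usual greedy step in Hilbert space; compare \cite{J}. Each new term increases $\int e_\al^2\,d\rho$ by at most $2+4K$. Thus, for every block $J$,
\begin{equation}\label{lln}
 \int\Big(\sum_{\al\in J}(a_\al b_\al-c)\Big)^2d\rho\le(2+4K)n .
\end{equation}

By (A) for $(u\PP)\times\PP$, a non-empty product of $b_\al$'s with distinct indices has mean zero on $G$. So the $b_\al$ are independent symmetric signs. Since $n$ is odd, the same is true of the functions
\[ \pi_j=\sgn\Big(\sum_{\al\in J(j,0)}b_\al\Big)\,\sgn\Big(\sum_{\al\in J(j,1)}b_\al\Big),\qquad j<\ka. \]
Therefore $\pi=(\pi_j)_{j<\ka}$ is measure preserving.

\medskip
\noindent\underline{Step 2}. The density $v$.

Let $C=\{x:x_j=\ep_j\text{ for }j\in F\}$, where $|F|\le N$. Put
\[ V=\prod_{j\in F}\Big(\prod_{\al\in J(j,0)}(1+\theta a_\al)\prod_{\al\in J(j,1)}(1+\ep_j\theta a_\al)\Big),\qquad v=uV. \]
Then $V$ is positive and bounded. Expanding the product and using (A), we get
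\begin{equation}\label{mass}
 \int V\,d\xi=\int d\xi,\qquad\xi\in\Xi.
\end{equation}
In particular, $v$ is a probability density and assertion (1) holds. As $(1\pm\theta a_\al)^2=1+\theta^2\pm2\theta a_\al$, the same argument gives
\begin{equation}\label{Vsq}
 \int V^2\,d\rho=(1+\theta^2)^{2n|F|}\|\rho\|\le Ke^{2Nt^2}.
\end{equation}

We claim that
\begin{equation}\label{decode}
 \int_{D\cap\{\pi\notin C\}}V\,d\rho\le\eta ,
\end{equation}
where $\pi$ is evaluated in the second variable. Let $J$ be one of the blocks used in $V$, and let $\theta_J=\pm\theta$ be the coefficient of $a_\al$ for $\al\in J$. Set
\[ h_\al=b_\al-\theta_Ja_\al b_\al,\qquad h=\sum_{\al\in J}h_\al,\qquad e=\sum_{\al\in J}(a_\al b_\al-c). \]
Then
\[ \sum_{\al\in J}b_\al=\theta_Jnc+\theta_Je+h. \]
Observe that $(1+\theta_Ja_\al)h_\al=(1-\theta^2)b_\al$. Hence, for $\al'<\al$ in $J$, every monomial in the expansion of $Vh_{\al'}h_\al$ has as its last factor either $b_\al$ or some $a_{\al''}$ with $\al''>\al$. By (A), the $h_\al$ are orthogonal in $L^2(V\rho)$. Since $|h_\al|\le2$, we have $\int h^2V\,d\rho\le4Kn$.

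At a point where $|c|\ge\delta$ and $\sgn\sum_{\al\in J}b_\al\ne\sgn(\theta_Jc)$, either $|h|\ge\theta n\delta/2$ or $|e|\ge n\delta/2$. By the Chebyshev and Cauchy--Schwarz inequalities, the set of such points has $V\rho$-measure at most
\[ \frac{16K}{\theta^2n\delta^2}+\frac{2}{n\delta}\|V\|_{L^2(\rho)}\|e\|_{L^2(\rho)} . \]
This is less than $\eta/(3N)$ by (\ref{const}), (\ref{lln}) and (\ref{Vsq}). There are at most $2N$ blocks to consider, and $\int_HV\,d\rho=\rho(H)<\eta/3$ by (\ref{mass}). At a point of $D$ outside $H$ and outside these exceptional sets, $\pi_j=\sgn(c)\sgn(\ep_jc)=\ep_j$ for every $j\in F$. This proves (\ref{decode}).

By (\ref{mass}), $\int V\,d\tau=\beta$. It follows from (\ref{decode}) that
\[ |\la T_\ka v,\psi\chi_{\{\pi\in C\}}\ra|=\Big|\int_{\{\pi\in C\}}V\,d\tau\Big|\ge\beta-\eta, \]
which gives assertion (2).

\medskip
\noindent\underline{Step 3}. The remaining coordinates.

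For every bounded measurable $g$ on $\{-1,1\}^\ka$, we have
\begin{equation}\label{off}
 \int(g\circ\pi)V\,d\tau'=\int g\,d\PP\cdot\int d\tau' .
\end{equation}
If $g$ does not depend on the coordinates in $F$, we also have
\begin{equation}\label{on}
 \int(g\circ\pi)V\,d\tau=\beta\int g\,d\PP .
\end{equation}
Each formula asserts the equality of two finite measures. It therefore suffices to check it when $g$ depends on finitely many coordinates. In that case, $g\circ\pi$ is the constant $\int g\,d\PP$ plus a linear combination of non-empty products $w$ of $b_\al$'s, taken from the blocks belonging to those coordinates. The constant is dealt with by (\ref{mass}). Every monomial in $wV$ is non-empty, so its $\tau'$-integral is zero by (A) and (B). This gives (\ref{off}). In the situation of (\ref{on}), $w$ and $V$ have no index in common. So no monomial in $wV$ has a factor $a_\al b_\al$, and (A) gives $\int wV\,d\tau=0$.

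Now let $g\in M^0_\ka$, represented by a function bounded everywhere by $\|g\|$. Let $g'(x)$ be the value of $g$ at the point obtained from $x$ by replacing $x_j$ with $\ep_j$ for $j\in F$. Then $g'=g$ on $C$, and $\int g'\,d\PP=g_C$. By (\ref{rep}), (\ref{off}), and (\ref{on}) applied to $g'$,
\[ \la Tv,\psi\cdot(g\circ\pi)\ra=\int(g\circ\pi)V\,d\tau=\beta g_C+\int\big((g-g')\circ\pi\big)V\,d\tau . \]
The last integral has modulus at most $2\eta\|g\|$ by (\ref{decode}). This is assertion (3).
\end{proof}

\begin{lem}\label{many}
If $\ka$ is admissible, there are arbitrarily large finite families of pairwise disjoint $\ka$-sites.
\end{lem}

\begin{proof}
Proposition~\ref{exist}, with $\G'=\emptyset$, provides a $\ka$-site $(u,B)$. Apply Proposition~\ref{block} with $\eta<\beta-\frac12$. The $2^N$ cylinders determined by a fixed set of $N$ coordinates yield $2^N$ disjoint $\ka$-sites $(v,B\cap\{\pi\in C\})$.
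\end{proof}

\section{Many sites}

We now put sites together in order to embed $\elinf$-sums into $X$. The interaction between different sites is controlled by a variant of Rosenthal's lemma \cite{R2}, in which indices of many kinds have to be retained. Its proof is an adaptation of Kupka's \cite{Ku}.

Let $\lam$ be an infinite cardinal, and let $\Theta$ be a non-empty directed set with $|\Theta|\le\lam$. Suppose that each element of a set $A$ is assigned a \emph{type} in $\Theta$. A subset of $A$ is \emph{large} if, for each $q\in\Theta$, it has at least $\lam$ elements of type $\ge q$. Since $\Theta$ is directed, a union of two sets is large only if one of them is large. Also, every large set contains $\lam$ pairwise disjoint large sets. Indeed, an induction of length $\lam$ selects distinct elements $i(\zeta,\zeta',q)$ of type $\ge q$, for $\zeta,\zeta'<\lam$ and $q\in\Theta$, and we may group them according to $\zeta$.

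\begin{lem}\label{ros}
Let $A$ be large, and let $(\xi_i)_{i\in A}$ be a uniformly bounded family of positive finitely additive measures on the power set of $A$. For each $\ep>0$, there is a large set $A'\subseteq A$ such that $\xi_i(A'\setminus\{i\})<\ep$ for all $i\in A'$.
\end{lem}

\begin{proof}
Suppose not. Choose disjoint large subsets $A_{\zeta,q}$ of $A$, for $\zeta<\lam$ and $q\in\Theta$. The elements $i\in A_{\zeta,q}$ with $\xi_i(A_{\zeta,q}\setminus\{i\})<\ep$ do not form a large set, so the other elements do. Pick one of the latter whose type is $\ge q$. The elements picked form a large set $A_1$, and
\[ \xi_i(A_1\setminus\{i\})\le\xi_i(A\setminus\{i\})-\ep,\qquad i\in A_1. \]
Repeat the argument with $A_1$ in place of $A$, and so on. After finitely many steps, the uniform bound is contradicted.
\end{proof}

\begin{lem}\label{family}
Let $\lam$ be infinite, and let $\cK$ be a non-empty set of cardinals such that $|\cK|\le\lam\le\nu(\ka)$ for all $\ka\in\cK$. Assume either that all members of $\cK$ are admissible, or that $\cK=\{0\}$ and $\lam>\ap_0$. Give $\Theta=\cK\times\N$ the product order. Then there are a large set $A$, with types $(\ka_i,N_i)$, and pairwise disjoint $\ka_i$-sites $(u_i,B_i)$, $i\in A$, such that each summand meets only countably many $B_i$, and
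\begin{equation}\label{cross}
 \int u_i\varphi_i\,d\mu<\frac1{12},\qquad\text{where }\ \varphi_i=\Phi\Big(\bigcup_{j\in A\setminus\{i\}}B_j\Big).
\end{equation}
\end{lem}

\begin{proof}
Begin with $A=\cK\times\N\times\lam$, the type being given by the first two coordinates. This set is large and has cardinality $\lam$. We first choose disjoint sites.

\medskip
\noindent\underline{Case 1}. $\lam>\ap_0$.

Well-order $A$ in type $\lam$. At stage $i$, the summands met by the earlier sets $B_j$ are indexed by a subset of an invariant set $\G'$ with $|\G'|<\lam\le|\G_{\ka_i}|$. Proposition~\ref{exist} gives a $\ka_i$-site with $B_i$ outside $\G'\times G$. In this case, each summand meets at most one $B_i$.

\medskip
\noindent\underline{Case 2}. $\lam=\ap_0$.

Identify $A$ with $\N$. By Lemma~\ref{many}, there are $\ka_j$-sites on whose sets a given integrable function has arbitrarily small integral. Hence we can choose $\ka_j$-sites $(u_j,B'_j)$ successively so that
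\[ \|\chi_{B'_j}T_{\ka_i}u_i\|<2^{-j}\big(\|\chi_{B'_i}T_{\ka_i}u_i\|-\tfrac12\big),\qquad i<j. \]
With $B_i=B'_i\setminus\bigcup_{j>i}B'_j$, the pairs $(u_i,B_i)$ are disjoint $\ka_i$-sites.

\medskip
In both cases, every union of sets $B_j$ is measurable. Apply Lemma~\ref{ros} to $\xi_i(A')=\int u_i\,\Phi(\bigcup_{j\in A'}B_j)\,d\mu$, and replace $A$ by the large subset obtained.
\end{proof}

\begin{pr}\label{lower}
\textup{(1)} $\elinf(\lam_0)\embeds X$.

\textup{(2)} Let $\lam$ be infinite, and let $\cK$ be a non-empty set of admissible cardinals such that $|\cK|\le\lam\le\nu(\ka)$ for all $\ka\in\cK$. If $\bar\ka=\sup\cK$, then $\elinf(\lam,M_{\bar\ka})\embeds X$.
\end{pr}

\begin{proof}
For sites given by Lemma~\ref{family}, we put $\beta_i=\|\chi_{B_i}T_{\ka_i}u_i\|>\frac12$, and fix $\psi_i$ with $|\psi_i|\le\chi_{B_i}$ and $\la T_{\ka_i}u_i,\psi_i\ra=\beta_i$. Sums of functions supported on the sets $B_i$ are taken pointwise.

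(1) Every infinite dimensional injective space contains $\elinf$ \cite{R2}. So let $\lam_0>\ap_0$, and apply Lemma~\ref{family} with $\cK=\{0\}$ and $\lam=\lam_0$. Define $U:\elinf(A)\to L^*$ by $Ux=\sum x_i\psi_i$. By Lemma~\ref{sing}(2) and (\ref{cross}),
\[ \|RUx\|\ge|\la u_i,RUx\ra|\ge\tfrac12|x_i|-\tfrac1{12}\|x\| \]
for each $i$. Thus $RU$ is bounded below, and $|A|\ge\lam_0$.

(2) Take the family given by Lemma~\ref{family}. Apply Proposition~\ref{block} to each site $(u_i,B_i)$, with $N=N_i$, $\eta=\frac1{12}$, and with $\varphi$ the restriction of $\varphi_i$ to the summand carrying $u_i$. Call the resulting map $\pi^i$. Let $P_i:M^0_{\bar\ka}\to M^0_{\ka_i}$ be the conditional expectation onto the coordinates below $\ka_i$. Choose disjoint large sets $A_\zeta\subseteq A$, $\zeta<\lam$. We define a contraction $U:\elinf(\lam,M^0_{\bar\ka})\to L^*$ by
\[ Ug=\sum_{\zeta<\lam}\ \sum_{i\in A_\zeta}\psi_i\cdot\big((P_ig^\zeta)\circ\pi^i\big),\qquad g=(g^\zeta)_{\zeta<\lam}. \]

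Fix $\zeta<\lam$ and a cylinder $C$ in $\{-1,1\}^{\bar\ka}$. As $A_\zeta$ is large, there is an $i\in A_\zeta$ such that $C$ has rank at most $N_i$ and involves only coordinates below $\ka_i$. Then $(P_ig^\zeta)_C=(g^\zeta)_C$. Let $v$ be the density which Proposition~\ref{block} associates with this cylinder at the site $i$. Write $Ug=f+f'$, where $f$ is the term with index $i$. Lemma~\ref{sing}(2) and Proposition~\ref{block}(3) give
\[ |\la v,Rf\ra|=|\la Tv,f\ra|\ge\tfrac12|(g^\zeta)_C|-\tfrac16\|g\|. \]
On the other hand, $|Rf'|\le\|g\|\varphi_i$. By Proposition~\ref{block}(1) and (\ref{cross}),
\[ |\la v,Rf'\ra|\le\|g\|\int v\varphi_i\,d\mu=\|g\|\int u_i\varphi_i\,d\mu\le\tfrac1{12}\|g\|. \]
Hence $\|RUg\|\ge\frac12|(g^\zeta)_C|-\frac14\|g\|$. Taking the supremum over $\zeta$ and $C$, and using (\ref{norm}), we find that $\|RUg\|\ge\frac14\|g\|$. So $\elinf(\lam,M^0_{\bar\ka})\embeds X$, and Proposition~\ref{easy} completes the proof.
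\end{proof}

\section{Isomorphic classes}

It remains to compare the subspaces of $X$ found in Proposition~\ref{lower} with the superspace in (\ref{upper}). This is a matter of cardinal arithmetic.

\begin{thm}\label{class}
Let $X$ be an infinite dimensional injective Banach space which is isomorphic to a dual space. Then there are an integer $r\ge0$ and cardinals
\[ \ap_0\le\lam_r<\dots<\lam_1\le\lam_0<\ka_1<\dots<\ka_r \]
such that
\[ X\sim\elinf(\lam_0)\oplus\elinf(\lam_1,M_{\ka_1})\oplus\dots\oplus\elinf(\lam_r,M_{\ka_r}). \]
In particular, $X$ is isomorphic to the $1$-injective space $L^\infty(\mu')$ for some direct sum $\mu'$ of probability measures.
\end{thm}

\begin{proof}
We may assume that $X=Y^*$, and use the notation above. To each $\g\in\G$ with $d_\g>\lam_0$, we attach an infinite cardinal $\lam(\g)$ and a set $\cK_\g$ of admissible cardinals so that
\[ \sup\cK_\g=d_\g,\qquad|\cK_\g|\le\lam(\g),\qquad\nu(\ka)=\lam(\g)\ \text{ for all }\ka\in\cK_\g. \]
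Observe first that $\nu$ is non-increasing. Since the cardinals are well-ordered, $\nu$ takes only finitely many values.

\medskip
\noindent\underline{Case 1}. $d_\g$ is admissible.

Take $\cK_\g=\{d_\g\}$ and $\lam(\g)=\nu(d_\g)$.

\medskip
\noindent\underline{Case 2}. $d_\g$ is not admissible.

Then $d_\g$ is a limit cardinal, and $\cf d_\g\le\nu(\ka')$ for all $\ka'<d_\g$. Let $\lam(\g)$ be the eventual value of $\nu(\ka')$ as $\ka'$ increases to $d_\g$. The successor cardinals between $\lam_0$ and $d_\g$ at which $\nu$ has this value are admissible, and they are cofinal in $d_\g$. Let $\cK_\g$ be a cofinal set of $\cf d_\g$ of them.

\medskip
For each of the finitely many values $\lam$ of $\lam(\g)$, put
\[ \Delta_\lam=\{\g:d_\g>\lam_0,\ \lam(\g)=\lam\},\qquad\cK^\lam=\bigcup_{\g\in\Delta_\lam}\cK_\g, \]
and let $\ka(\lam)=\sup\cK^\lam=\sup\{d_\g:\g\in\Delta_\lam\}$. If $\ka$ is the least member of $\cK^\lam$, then $\Delta_\lam\subseteq\G_\ka$. Hence $|\Delta_\lam|\le\nu(\ka)=\lam$, and so $|\cK^\lam|\le\lam$. By Propositions~\ref{easy} and~\ref{lower}(2),
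\[ \Big(\sum_{\g\in\Delta_\lam}\oplus M_{d_\g}\Big)_{\elinf}\embeds\elinf(\lam,M_{\ka(\lam)})\embeds X. \]
For the other indices, Propositions~\ref{easy} and~\ref{lower}(1) give
\[ \Big(\sum_{d_\g\le\lam_0}\oplus M_{d_\g}\Big)_{\elinf}\embeds\elinf(\lam_0)\embeds X. \]

Let $Z$ be the direct sum of $\elinf(\lam_0)$ and the finitely many spaces $\elinf(\lam,M_{\ka(\lam)})$. Then $X\embeds Z$ by (\ref{upper}). Each term of $Z$ is injective and isomorphic to its own countable $\elinf$-sum. Applying the first part of Theorem~\ref{pdm} to the terms one at a time, we get $X\sim X\oplus Z$. Thus $Z\embeds X$, and the second part gives $X\sim Z$.

Finally, if $\lam<\lam'$ and $\ka(\lam)\le\ka(\lam')$, then the term with index $\lam$ embeds into the term with index $\lam'$. It may be omitted by Theorem~\ref{pdm}. As $\lam\le\lam_0<\ka(\lam)$ for every $\lam$, the remaining terms can be ordered as stated.
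\end{proof}

When $X$ contains no copy of $\elinf(\ap_1)$, one cardinal is enough.

\begin{thm}\label{ccc}
Let $Y^*$ be infinite dimensional and injective, and suppose that $\elinf(\ap_1)\not\embeds Y^*$. Then $Y^*\sim L^\infty(\{-1,1\}^\ka)$, where $\ka=\dens Y$.
\end{thm}

\begin{proof}
By Proposition~\ref{lower}(1), $\G$ is countable. Hence $\ka=\sup_\g d_\g$, and $\nu$ is identically $\ap_0$. By (\ref{upper}) and Proposition~\ref{easy}, $Y^*\embeds M_\ka$. If $\ka=\ap_0$, then $M_\ka\embeds\elinf\embeds Y^*$. If $\ka>\ap_0$, then $\ka(\ap_0)=\ka$ in the preceding proof, so that again $M_\ka\embeds Y^*$. Now apply Theorem~\ref{pdm}.
\end{proof}

\noindent{\bf Remark}. Rosenthal \cite{R1} proved that the spaces $M_\ka$, $\ka\ge\ap_0$, are pairwise non-isomorphic. So the density character of a predual is a complete isomorphic invariant for the spaces in Theorem~\ref{ccc}. We do not claim that the cardinals in Theorem~\ref{class} are always determined by $X$. The predual is used essentially, through (\ref{fix}), and the argument gives no information about injective spaces which are not isomorphic to dual spaces.

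\begin{thebibliography}{99}

\bibitem{A} A. Avil\'es, F. Cabello S\'anchez, J. M. F. Castillo, M. Gonz\'alez and Y. Moreno, \emph{On separably injective Banach spaces}, Adv. Math. \textbf{234} (2013), 192--216.

\bibitem{G} A. Grothendieck, \emph{Une caract\'erisation vectorielle-m\'etrique des espaces $L^1$}, Canad. J. Math. \textbf{7} (1955), 552--561.

\bibitem{H} R. Haydon, \emph{On dual $L^1$-spaces and injective bidual Banach spaces}, Israel J. Math. \textbf{31} (1978), 142--152.

\bibitem{JS} W. B. Johnson and G. Schechtman, \emph{Subspaces of $L_p$ that embed into $L_p(\mu)$ with $\mu$ finite}, Israel J. Math. \textbf{203} (2014), 211--222.

\bibitem{J} L. K. Jones, \emph{A simple lemma on greedy approximation in Hilbert space and convergence rates for projection pursuit regression and neural network training}, Ann. Statist. \textbf{20} (1992), 608--613.

\bibitem{KR} P. Koszmider and M. Rojek, \emph{Almost disjoint families and some automorphic and injective properties of $\ell_\infty/c_0$}, arXiv:2509.22376.

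\bibitem{Ku} J. Kupka, \emph{A short proof and generalization of a measure theoretic disjointization lemma}, Proc. Amer. Math. Soc. \textbf{45} (1974), 70--72.

\bibitem{La} H. E. Lacey, \emph{The Isometric Theory of Classical Banach Spaces}, Springer, 1974.

\bibitem{Le} D. H. Leung, \emph{Isomorphic classification of atomic weak $L^p$ spaces}, arXiv preprint, August 1994.

\bibitem{Li} J. Lindenstrauss, \emph{On complemented subspaces of $m$}, Israel J. Math. \textbf{5} (1967), 153--156.

\bibitem{LR} J. Lindenstrauss and H. P. Rosenthal, \emph{The $\mathcal{L}_p$ spaces}, Israel J. Math. \textbf{7} (1969), 325--349.

\bibitem{R1} H. P. Rosenthal, \emph{On injective Banach spaces and the spaces $L^\infty(\mu)$ for finite measures $\mu$}, Acta Math. \textbf{124} (1970), 205--248.

\bibitem{R2} H. P. Rosenthal, \emph{On relatively disjoint families of measures, with some applications to Banach space theory}, Studia Math. \textbf{37} (1970), 13--36.

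\bibitem{S} H. H. Schaefer, \emph{Banach Lattices and Positive Operators}, Springer, 1974.

\bibitem{YH} K. Yosida and E. Hewitt, \emph{Finitely additive measures}, Trans. Amer. Math. Soc. \textbf{72} (1952), 46--66.

\end{thebibliography}

\end{document}
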